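\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\km}{{\mathcal M}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\ks}{{\mathcal S}}
\newcommand{\ku}{{\mathcal U}}
\newcommand{\gM}{{\mathfrak M}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\pt}{{\mathrm{pt}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
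\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\At}{At}

\begin{document}
\title[Moduli spaces on Enriques categories]{Irreducibility of moduli spaces on\\ Enriques categories of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moduli spaces of semistable objects in the Kuznetsov component of a smooth quartic double solid or Gushel--Mukai threefold are shown to be connected, for every such threefold and every numerical class. Apart from exceptions in dimensions three and five they are irreducible and normal, and from dimension eleven on they are locally factorial. For primitive classes with moduli of dimension at least six, the general fibre of the Abel--Jacobi map has Kodaira dimension zero.
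\end{abstract}

\maketitle

\section{Introduction}

Is a moduli space of semistable objects in the Kuznetsov component of a Fano threefold irreducible?

Let $X$ be a smooth complex Fano threefold of Picard rank one, either of index $2$ and degree $\geq2$ or of index $1$ and degree $\geq10$. Its Kuznetsov component $\Ku(X)\subset D^b(X)$ carries a Serre-invariant stability condition, unique up to the action of $\widetilde{\mathrm{GL}}{}^+_2(\IR)$; see \cite{BLMS} and the references in \cite[\S1.2]{PPZ}. Hence every non-zero numerical class $v$ has a canonical moduli space $M_v$ of semistable objects. Three situations occur:

1) $\Ku(X)$ is the derived category of a curve or of a Kronecker quiver. Then irreducibility is classical.

2) $X$ is a cubic threefold or has degree $14$. Here Li, Lin, Pertusi and Zhao \cite{LLPZ} have proved that all $M_v$ are irreducible, and that for large primitive $v$ the general fibre of the Abel--Jacobi map is a Fano manifold.

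3) $X$ is a quartic double solid or a Gushel--Mukai threefold. The Serre functor is then $\tau[2]$ for an involution $\tau$, as on an Enriques surface. The numerical Grothendieck group with the form $|v|^2:=-\chi(v,v)$ is the square lattice $\IZ^2$.

In the third case the spaces $M_v$ have been described for the smallest classes. For $|v|^2=1$ they come from surfaces of lines and conics \cite{PY,JLLZ}. For $|v|^2=2$, Altavilla, Petkovi\'c and Rota \cite{APR} found two irreducible components on a general double solid, and on Gushel--Mukai varieties this class leads to EPW cubes \cite{FGLZ}. Perry, Pertusi and Zhao \cite{PPZ} showed that $M_v$ is never empty. They also proved smoothness for general $X$ and primitive $v$, with $|v|^2$ odd in the case of double solids. In \cite[\S1.4]{PPZ} they ask for the number of irreducible components, the singularities and the Kodaira dimension of $M_v$. Our main result needs no assumption of genericity or primitivity:\\

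\noindent{\bf Theorem A} --- {\sl Let $X$ be a smooth quartic double solid or Gushel--Mukai threefold and let $v\neq0$. Then $M_v$ is connected, reduced and of pure dimension $|v|^2+1$. It is irreducible and normal unless $|v|^2=4$, or $|v|^2=2$ and $X$ is a double solid. It is locally factorial if $|v|^2\geq10$.}\\

Let $(J,\Theta)$ be the intermediate Jacobian of $X$, which has dimension $10$, and let $a:M_v\to J$ be the Abel--Jacobi map. The next theorem answers Question 8.11 of \cite{LLPZ} for primitive classes, in the way expected there.\\

\noindent{\bf Theorem B} --- {\sl Assume in addition that $v$ is primitive and $|v|^2\geq5$. Then $M_v$ has canonical Gorenstein singularities and $K_{M_v}\equiv2a^*\Theta$. The components of a general fibre of $M_v\to a(M_v)$ have Kodaira dimension $0$. If $|v|^2>25$, then $a$ is surjective and $M_v$ has Kodaira dimension $10$.}\\

The difficult point is connectedness. On a K3 surface it follows from an argument of Mukai \cite{Mukai}, extended to all dimensions by Kaledin, Lehn and Sorger \cite{KLS}: the top Chern class of $\RHom(F,-)[1]$ on a compact component detects whether $F$ lies on that component. The proof for cubic threefolds is of the same kind, and Nuer \cite{Nuer} has applied the argument to isotropic classes on Enriques surfaces. In our situation the complex jumps at two points, $F$ and $\tau F$. Their contributions are $1$ and $(-1)^{\dim M_v}$, so they cancel in odd dimension. Nor is there a surface on which one could reduce to sheaves of small rank, as in the work of Nuer and Yoshioka \cite{Nuer,Yoshioka}.

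We use two finer invariants. The first is the variation of the same Chern class along loops. It excludes any extra component on which $a$ is not constant. The second is the next Chern class, integrated along the fibres of a family of moduli spaces, which turns out to be minus the Hodge class of the family. To exploit this we need a family whose Hodge class is not torsion. We obtain one by joining Gushel--Mukai threefolds to double solids. That the two categories are deformation equivalent is a theorem of Bayer and Perry \cite{BP} and of Kuznetsov and Shinder \cite{KS}. Our family is a global version of the one in \cite{BP}; such families of K3 surfaces are also studied by Liu \cite{Liu}.

\section{Notation, conventions and plan of the paper}

\subsection{Conventions.}
We work over $\IC$, and cohomology has rational coefficients. A quartic double solid is a double cover of $\IP^3$ branched along a smooth quartic. A Gushel--Mukai (GM) threefold is either a smooth quadric section of $\Gr(2,5)\cap\IP^7$ (the ordinary case), or a double cover of the smooth quintic threefold $V=\Gr(2,5)\cap\IP^6$ branched along a smooth quadric section (the special case). The two cases together form a smooth irreducible stack \cite{KP2}.

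By an alteration we mean any proper surjective morphism from a smooth quasi-projective variety. It is injective on cohomology if the target is smooth.

\subsection{General assumptions.}\label{ss:ass}
Let $\kd$ be the derived category of a projective K3 surface or the Kuznetsov component of a GM fourfold, with a $\IZ/2$-action generated by $\iota$. Let $\kc=\kd^{\IZ/2}$, and let $\tau$ be the twist by the sign character. The forgetful functor $\pi^*:\kc\to\kd$ has a two-sided adjoint $\pi_*$, with $\pi^*\pi_*=1\oplus\iota$ and $\pi_*\pi^*=1\oplus\tau$. Let $P$ be the invariant part of the Mukai lattice of $\kd$, and let $\Lambda=P^\perp$. The class $v(E)\in P$ of $E\in\kc$ is the Mukai vector of $\pi^*E$. On $P$ we write $v\cdot v':=\frac12\langle v,v'\rangle$. We say that $\kc$ satisfies $(*)$ if:
\begin{enumerate}
\item $P$ has a basis $e_1,e_2$ of algebraic classes with $e_i\cdot e_j=\delta_{ij}$, and $\Lambda$ contains no algebraic class of square $-2$.
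\item The Serre functor of $\kc$ is $\tau[2]$, and $\chi(E,F)=-v(E)\cdot v(F)$.
\item $\kc$ is equipped with a $\tau$-invariant stability condition whose central charge is an isomorphism $P_\IR\to\IC$.
\end{enumerate}
Such a stability condition corresponds to an $\iota$-invariant one on $\kd$, and $\pi^*$ and $\pi_*$ preserve semistability and phases. We say that $\kc$, or its Mukai lattice, is {\sl of quartic type} if the dual lattice $\Lambda^*$ contains an algebraic class of square $-1$.

The categories $\Ku(X)$ of Theorem A satisfy $(*)$, and those of GM threefolds are not of quartic type. For the double covers, $\kd$ is the derived category of the branch surface, and for an ordinary GM threefold it comes from the opposite GM fourfold; see \cite{KP1}, \cite[\S\S4, 5]{BP} and \cite{PPZ}. In the ordinary case the absence of the two kinds of algebraic classes is O'Grady's theorem \cite[Thm.\ 1.3]{OG}, combined with the comparison of periods in \cite{DK}. For the double covers we check it in section \ref{sec:family}.

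\subsection{Moduli spaces and families.}
Write $v=mv_0$ with $v_0$ primitive and $m\geq1$, fix a phase, and put $d:=|v|^2+1$. Let $\gM_v$ be the stack of semistable objects of class $v$ and $M_v$ its good moduli space. For $\Ku(X)$ this is a proper algebraic space, and it is non-empty by \cite[Thms.\ 1.1, 1.3]{PPZ}. For semistable $E,F$ of the same phase, $\Ext^i(E,F)$ vanishes unless $0\leq i\leq2$, and $\Ext^2(E,F)=\Hom(F,\tau E)^*$.

A {\sl good family} is a smooth proper category over a smooth connected variety $B$, with fibres satisfying $(*)$, such that the relative stacks of semistable objects are of finite type and have good moduli spaces $\km_v$ that are proper over $B$. Smooth families of double solids or GM threefolds give good families \cite[Thm.\ 21.24, Cor.\ 26.2]{BLMNPS}.

\subsection{Universal families.}\label{ss:univ}
A space of stable objects carries a universal family $\ke$, twisted by a torsion Brauer class. The twist disappears on a suitable alteration. Chern characters of complexes built from $\ke$ are defined up to a common factor $\exp(t)$ with $t\in H^2$. We fix this factor by choosing $G\in\kd$ with $\chi(G,\pi^*E)\neq0$ and requiring $c_1(\RHom(G,\pi^*\ke))=0$. This normalisation is $\tau$-invariant.

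We shall use the positivity lemma of Bayer and Macr\`\i\ (\cite{BM}, \cite[Thm.\ 21.25]{BLMNPS}) in the following form. If $\kf$ is a family of semistable objects of class $v$ over a smooth projective curve $N$, not all S-equivalent, then the class of $R\Gamma(N,\kf)$ is not proportional to $v$.

\subsection{Strategy.}
Section \ref{sec:local} bounds the singular locus of $\gM_v$. This gives normality, and shows that the number of connected components is constant in good families. Section \ref{sec:chern} computes two Chern classes of the Ext complex. In section \ref{sec:AJ} the first of them is used to show that an extra component on a very general GM threefold must be of a very special kind. Section \ref{sec:family} constructs a good family with non-zero Hodge class, and in section \ref{sec:conn} the second Chern class rules out the remaining components. Section \ref{sec:fact} completes the proofs of Theorems A and B.

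\section{Local structure}\label{sec:local}

\subsection{Fixed objects.}\label{ss:fixed}
Let $\kc$ satisfy $(*)$. Call a stable object $E$ {\sl fixed} if $E\cong\tau E$. Then $E=\pi_*F$ for a stable $F\not\cong\iota F$, unique up to $\iota$. Let $w$ be the Mukai vector of $F$, so that $v=w+\iota w$, and put $\delta:=w-\iota w\in\Lambda$. The fixed objects near $E$ form a family of dimension $\langle w,w\rangle+2=d-c$, where
$$c=c(E):=\tfrac12|v|^2-1-\tfrac14\langle\delta,\delta\rangle,
\qquad\ext^1(F,\iota F)=\langle w,\iota w\rangle=c+1 .$$
Note that $c\equiv d\bmod2$. The algebraic part of $\Lambda$ is even and negative definite, and it has no roots. So there are two possibilities:
\begin{equation}\label{eq:c}
\delta=0,\ v\in2P,\ c=\tfrac12|v|^2-1;\qquad\text{or}\qquad\delta\neq0,\ c\geq\tfrac12|v|^2 .
\end{equation}
In particular $c\geq1$. If $c=1$, then either $\delta=0$ and $|v|^2=4$, or $|v|^2=2$ and $\langle\delta,\delta\rangle=-4$. In the latter case $\delta/2\in\Lambda^*$ shows that $\kc$ is of quartic type.

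\begin{proposition}\label{prop:local}---
The stack $\gM_v$ is a reduced local complete intersection of pure dimension $|v|^2$, and the stable non-fixed objects are dense in it. It is normal unless $|v|^2=4$, or $|v|^2=2$ and $\kc$ is of quartic type. If $|v|^2\geq10$, it is regular in codimension $\leq3$.
\end{proposition}

\begin{proof}
1. The versal deformation space of $E$ is cut out in $\Ext^1(E,E)$ by $\ext^2(E,E)$ equations. Hence all components of $\gM_v$ have dimension $\geq|v|^2$, and $\gM_v$ is smooth at $E$ unless $\Hom(E,\tau E)\neq0$. Put $s=|v_0|^2$ and write $v(T)=n(T)v_0$ for semistable $T$ of the given phase.

2. We adapt Crawley-Boevey's stratification by top-types \cite{CB}. Put $K_0=E$. Given $K_{j-1}\neq0$, choose a stable quotient $T$ of the same phase. Let $Q_j$ be the largest quotient of $K_{j-1}$ that is a direct sum of copies of $T$ and $\tau T$, and let $K_j$ be the kernel. This stops after $r$ steps. Put $n_j=n(Q_j)$ and $h_j=\hom(Q_j,Q_j)$.

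Let $j'>j$ be the next index that belongs to the same orbit $\{T,\tau T\}$. The object $K_j/K_{j'-1}$ has no factor in this orbit. By the maximality of $Q_{j'}$ we get
$$\ext^2(Q_j,K_j)=\hom(K_j,\tau Q_j)\leq\hom(Q_{j'},\tau Q_j)\leq\tfrac12(h_j+h_{j'}).$$
If there is no such index, then $\Ext^2(Q_j,K_j)=0$. Hence the sum of $\ext^2(Q_j,K_j)-h_j$ over the indices of one orbit is at most $-1$.

For given $K_j$ and $Q_j$ the stack of extensions has dimension
$$\ext^1(Q_j,K_j)-\hom(Q_j,K_j)=s\,n_j\,n(K_j)+\ext^2(Q_j,K_j),$$
and the automorphisms of $Q_j$ contribute $-h_j$. Each orbit moves in a family of dimension $s\,n(T)^2+1-c(T)$, where $c(T):=0$ if $T$ is not fixed. So the objects with given discrete data form a locus of dimension at most $|v|^2-\gamma$, where
$$\gamma=s\sum_{i<j}n_in_j+s\Big(\sum_jn_j^2-\sum_{\rm orbits}n(T)^2\Big)+\sum_{\rm orbits}c(T).$$

3. All three terms are non-negative. For stable $E$ we have $\gamma=c(E)$. Let $E$ be strictly semistable. If $r=1$, the bracket is at least $\frac34m^2\geq m$. If $r\geq2$, the first sum is at least $m-1$. If moreover $\Hom(E,\tau E)\neq0$, then some factor is fixed or some orbit contributes two factors, so one of the other two terms is positive. Thus the strictly semistable locus has $\gamma\geq1$, and its singular part has $\gamma\geq s(m-1)+1\geq2$.

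It follows that $\gM_v$ is a generically smooth local complete intersection of dimension $|v|^2$, hence reduced. Normality follows from \ref{ss:fixed} and Serre's criterion. If $|v|^2=sm^2\geq10$, then $c\geq4$ for fixed objects of class $v$ by \eqref{eq:c}, and $s(m-1)+1\geq4$ if $m\geq2$.
\end{proof}

Reducedness and normality pass to good moduli spaces, and $M_v$ has pure dimension $d$.

\begin{corollary}\label{cor:flat}---
In a good family, $\km_v\to B$ is flat and the number of connected components of its fibres is constant.
\end{corollary}

\begin{proof}
The relative versal deformation space of $E$ is cut out in $\Ext^1(E,E)\times B$ by $\ext^2(E,E)$ equations \cite{TV}. Its fibres have the expected dimension, so it is flat over $B$. Good moduli spaces inherit flatness and commute with base change \cite{Alper}. Thus $\km_v\to B$ is flat and proper with reduced fibres, and its Stein factorisation is \'etale.
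\end{proof}

\section{Two Chern classes}\label{sec:chern}

Consider a good family, possibly over a point. Let $\km'\subset\km_v$ be a connected component that consists of stable objects, with universal family $\ke$. Let $N\to B$ be a morphism from a smooth connected space, and let $\kf$ be a possibly twisted family of semistable objects $F_n$ of class $v$ over $N$. On $Z:=N\times_B\km'$ put
$$\xi_\kf:=\RHom(\kf,\ke)[1],\qquad\Delta:=\{(n,E)\mid E\cong F_n\},\qquad\Gamma:=\{(n,E)\mid E\cong\tau F_n\}.$$
Each of $\Delta$ and $\Gamma$ is either empty or a section of $p:Z\to N$. The following lemma is a variant of the computations in \cite[\S4]{KLS} and \cite{Markman}.

\begin{lemma}\label{lem:chern}---
Assume that $\Delta\cap\Gamma=\emptyset$. Let $L$ be the line bundle $\Hom(\kf,\ke)$ on $\Delta$, and let $L'$ be the line bundle $\Ext^2(\kf,\ke)$ on $\Gamma$. Then
\begin{align}
c_d(\xi_\kf)&=[\Delta]+(-1)^d[\Gamma],\label{eq:cd}\\
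c_{d+1}(\xi_\kf)&=-c_1(L)[\Delta]-(-1)^dc_1(L')[\Gamma].\label{eq:cd1}
\end{align}
\end{lemma}

\begin{proof}
The formulas are compatible with tensoring by a line bundle. They can be checked on a topological projective bundle that kills the Brauer class, so we may ignore twists.

Outside $\Delta\cup\Gamma$ the complex $\xi_\kf$ is a vector bundle of rank $d-1$. Now $H^*(BU,BU(d-1))$ is the ideal generated by the $c_k$ with $k\geq d$. Hence these classes lift canonically to cohomology with supports in $\Delta\cup\Gamma$, and can be computed in a tubular neighbourhood. There $p$ is smooth, as no fixed object occurs.

Near $\Delta$ the complex is represented by a map $L\to W$ from a line bundle to a bundle of rank $d$. Its derivative along the fibres of $p$ is the Kodaira--Spencer isomorphism, so it vanishes transversally along $\Delta$. We have
$$c_{d+j}(W-L)=(-c_1(L))^j\,c_d(W\otimes L^{-1}).$$
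This also holds with supports, because in the universal case multiplication by the Euler class is injective. It gives the contribution of $\Delta$.

Near $\Gamma$ the complex is represented by a map $W\to L'$. Its derivative is the Serre duality pairing, so it vanishes transversally too. Here $c_d(W\otimes L'^{-1})=(-1)^d[\Gamma]$, and the same identity applies.
\end{proof}

\begin{lemma}\label{lem:delta}---
Let $\kc=\Ku(X)$, and let $M'\subset M_v$ be a connected component that consists of stable objects. Then every fixed object in $M'$ has $\delta\neq0$.
\end{lemma}

\begin{proof}
Otherwise $v=2w$ with $w\in P$. The stable objects $F\in\kd$ with Mukai vector $w$ and $\pi_*F\in M'$ form an \'etale double cover of a union of components of the fixed locus of $\tau$ on $M'$ \cite[Thm.\ 1.8]{PPZ}. So the space of stable objects in $\kd$ with Mukai vector $w$ has a compact component $Y$ with $\pi_*Y\subset M'$. By \cite[Thm.\ 4.1]{KLS}, such a component contains every semistable object with Mukai vector $w$. That theorem is stated for sheaves, but its proof uses only Serre duality and Riemann--Roch, and applies to $\kd$. Hence $\pi^*E\in Y$ for $E\in M_w$. This is absurd, because $\pi_*\pi^*E=E\oplus\tau E$ is not stable.
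\end{proof}

\section{The Abel--Jacobi map}\label{sec:AJ}

\subsection{K\"unneth components.}
In this section $\kc=\Ku(X)$. The odd cohomology of $X$ is $H^3(X)$, and its even cohomology is algebraic. A family $\kf$ of objects of $\Ku(X)$ over a smooth compact space $N$ is orthogonal to the two exceptional bundles that define $\Ku(X)$. Therefore
$$\ch(\kf)=y_1\ch(e_1)+y_2\ch(e_2)+\ch^{\rm odd}(\kf)$$
with $y_i\in H^{\rm even}(N)$ and $\ch^{\rm odd}(\kf)\in H^{\rm odd}(N)\otimes H^3(X)$. The component in $H^1(N)\otimes H^3(X)$ is a morphism of Hodge structures
$$\alpha_\kf:H_1(N)\to H^3(X)=H_1(J).$$
Up to sign it is induced by the Abel--Jacobi map $a:N\to J$, $n\mapsto c_2(F_n)-c_2(F_{n_0})$.

The functor $\tau^{-1}$ is $-\otimes\omega_X^{-1}[-1]$ followed by mutations through exceptional bundles. So $\tau$ changes the sign of $\ch^{\rm odd}$, whereas it fixes the $y_i$.

In the Riemann--Roch formula for $\RHom(\kf,\kf)$ the even part contributes $-y_1^\vee y_1-y_2^\vee y_2$, which has no term in $H^2(N)$. Hence
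\begin{equation}\label{eq:K}
c_1(\RHom(\kf,\kf))=\int_X\alpha_\kf^2=2a^*\Theta .
\end{equation}
The sign is fixed by the Hodge--Riemann relations: if $N$ is a curve, then $\alpha_\kf$ is a primitive $(2,2)$-class on $N\times X$.

In both families the monodromy on $H^3(X)$ is Zariski dense in the symplectic group, by Lefschetz theory \cite{Deligne,CT}. So $J$ is simple for very general $X$. Irreducible subvarieties $A,A'$ of a simple abelian variety $J$ satisfy \cite{Debarre}
\begin{equation}\label{eq:sum}
\dim(A+A')=\min\{\dim A+\dim A',\ \dim J\}.
\end{equation}

\begin{proposition}\label{prop:image}---
Let $X$ be very general and $v=k_1e_1+k_2e_2$ primitive. Then $\dim a(M_v)\geq\min\{10,\ 2\max|k_i|\}$.
\end{proposition}

\begin{proof}
1. Let $|v|^2=1$. Then $M_v$ is a smooth surface \cite[Thms.\ 1.1, 1.3]{PPZ}, so $\tau$ acts freely. Let $Y=M_v/\tau$. By \eqref{eq:cd}, applied on $M_v\times M_v$, every class in $H^*(Y)$ is a polynomial in the K\"unneth components of $\ch(\ke)$. Thus $Y$ is connected. We have $b_1(Y)=0$, since the components of degree one are anti-invariant. Moreover $H^2(Y)$ lies in the span of $a^*H^2(J)$ and two algebraic classes. If $\dim a(M_v)\leq1$, this gives $p_g(Y)=0$ and $b_2(Y)\leq3$. Noether's formula then yields $K_Y^2=10-b_2(Y)>0$, whereas $K_Y^2=0$ by \eqref{eq:K}. So $a$ is generically finite on some component of $M_v$.

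2. Let $v',v''$ be a basis of $P$, with phases $\phi'<\phi''<\phi'+1$. Every non-split extension $E'\to E\to E''$ of stable objects of these classes is stable, as observed in \cite[\S2]{LLPZ}. Indeed, the classes of the Harder--Narasimhan factors of $E$ are non-negative integral combinations of $v'$ and $v''$. A destabilising subobject would therefore have class $v''$ and would split the extension. Note also that $\Ext^i(E'',E')=0$ for $i\neq1,2$, and that $a(E)=a(E')+a(E'')$ for suitable base points.

3. Let $|v|^2=2$, and write $v=v'+v''$ with $v',v''$ orthonormal. Let $M',M''$ be components of $M_{v'},M_{v''}$ whose images $A',A''\subset J$ are surfaces, and fix $E'\in M'$. The locus of $E''\in M''$ with $\Ext^1(E'',E')\neq0$ is the zero set of a section of $\det\RHom(\ke'',E')$. Since $v'\cdot v''=0$, this bundle has non-zero degree on every curve, by \ref{ss:univ}. So the locus meets every curve, and it contains a curve that is not contracted by $a$.

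By step 2, for each $x\in A'$ the set $a(M_v)$ contains a curve lying in $x+A''$. If $\dim a(M_v)\leq1$, a single irreducible curve $C$ would satisfy $C-A'\subset A''$. This contradicts \eqref{eq:sum}.

4. Any other primitive $v$ is $ke+lf$ with $|e|^2=1$, $|f|^2=2$, $e\cdot f=1$ and $k,l>0$. Here $k+l=\max|k_i|$. It is the sum of two vectors $v',v''$ in the cone spanned by $e$ and $f$ that form a basis of $P$. As $v'\cdot v''>0$, every pair $(E',E'')$ has a non-split extension. Hence $a(M_v)\supset a(M_{v'})+a(M_{v''})$, and we conclude by induction and \eqref{eq:sum}.
\end{proof}

\subsection{The induction hypothesis.}\label{ss:ind}
Connectedness will be proved by induction on the multiplicity $m$, as in \cite[Thm.\ 4.4]{KLS}. Consider the assertion
$$(**)\qquad\text{the moduli spaces of all classes of multiplicity $<m$ are connected.}$$
If $m\geq2$, it implies that the strictly semistable locus of $M_v$ is connected. Indeed, this locus is covered by the images of the spaces $M_{kv_0}\times M_{(m-k)v_0}$, and all of them contain the points $F^{\oplus m}$ with $F\in M_{v_0}$.

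We call a connected component $M'\subset M_v$ {\sl null} if it consists of stable objects, is preserved by $\tau$, and satisfies
$$\int_{M'}zz'=0\qquad\text{for all }z,z'\in H^*(M')\text{ with }\tau^*z=-z .$$

\begin{proposition}\label{prop:null}---
Let $X$ be a very general GM threefold. Assume $(**)$, and suppose that $M_v$ is disconnected. Then $d$ is odd, $\tau$ preserves every connected component, and some component is null.
\end{proposition}

\begin{proof}
1. By Proposition \ref{prop:image} there is a family $\kf_0$ of class $v_0$ over a curve with $\alpha_{\kf_0}\neq0$. Let $M^0$ be the component that contains the family $\kf_0^{\oplus m}$, and let $M'$ be any other component. By \ref{ss:ind}, $M'$ consists of stable objects. The period map is dominant \cite{OG,DK}, so $\Lambda$ has no non-zero algebraic class. By Lemma \ref{lem:delta}, $M'$ contains no fixed object. In particular it is smooth.

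Let $\kf$ be a family of class $v$ over $N$. Modulo $H^{\geq2}(N)$, the class $\ch(\kf)$ is determined by $v$ and $\alpha_\kf$. By Riemann--Roch, the components of $c_d(\xi_\kf)$ in $H^0(N)\otimes H^{2d}(M')$ and $H^1(N)\otimes H^{2d-1}(M')$ are therefore given by
$$\varepsilon\in\IQ\qquad\text{and}\qquad\mu\circ\alpha_\kf:H_1(N)\to H_1(M').$$
Here the number $\varepsilon$ and the linear map $\mu:H^3(X)\to H_1(M')$ do not depend on $\kf$.

2. Suppose that $\tau M'\neq M'$. We apply \eqref{eq:cd} to $\kf=\ke$ and to $\kf=\tau\ke$ over $N=M'$, and find
$$\varepsilon=1=(-1)^d,\qquad\mu\alpha_\ke=\mathrm{id},\qquad-\mu\alpha_\ke=(-1)^d\,\mathrm{id}.$$
Hence $H_1(M')=0$. A family outside $M'\cup\tau M'$ would give $\varepsilon=0$, so $M^0=\tau M'$. Then $H_1(M^0)=0$, contrary to $\alpha_{\kf_0}\neq0$. Thus $\tau$ preserves every $M'$, and hence also $M^0$.

3. The family $\kf_0^{\oplus m}$ now gives $\varepsilon=0$ and $\mu\alpha_{\kf_0}=0$. The family $\ke$ gives $\varepsilon=1+(-1)^d$, so $d$ is odd, and $\mu\alpha_\ke=1-\tau_*$. Since $\alpha_\ke\tau_*=-\alpha_\ke$, we obtain
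$$\alpha_\ke\,\mu\,\alpha_\ke=2\alpha_\ke .$$
If $\alpha_\ke\neq0$, it is surjective because $J$ is simple. Then $\alpha_\ke\mu=2$ and $\mu$ is injective, a contradiction. Therefore $\alpha_\ke=0$.

4. Let $\rho:N\to M'$ be an alteration on which $\ke$ becomes an untwisted family $\kf$. We claim that all of $\ch^{\rm odd}(\kf)$ vanishes. By relative duality the complex $\RHom_X(\kf,\kf\otimes\omega_X)$ on $N$ has cohomology $\rho^*\Omega_{M'}$ in degree $2$ and $\ko_N$ in degree $3$. Hence
$$\Ext^2_{N\times X}(\kf,\kf\otimes\omega_X)=H^0(N,\rho^*\Omega_{M'}).$$
Split the Atiyah class of $\kf$ as $\At_N+\At_X$. For $\gamma\in H^1(X,\Omega_X^2)$, the product $\eta=\gamma\wedge\At_X$ lies in this group. By the Atiyah class formula for the Chern character, $\int_X\gamma\cdot\ch_{k+1}(\kf)$ is a non-zero multiple of
$$\int_X\tr(\eta\circ\At_N^k)\in H^{k-1}(N,\Omega_N^k).$$
As $\At_N$ induces the Kodaira--Spencer map, for $k=1$ this is the image of $\eta$ under the injection $\rho^*\Omega_{M'}\to\Omega_N$. It vanishes by step 3. So $\eta=0$, and the classes vanish for all $k$. The claim follows, since $H^3(X,\IC)=H^{2,1}\oplus H^{1,2}$ and $\ch(\kf)$ is rational.

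5. Consequently $\ch(\kf)=\ch(\tau\kf)$, and $c_d(\xi_\kf)=c_d(\xi_{\tau\kf})$. By \eqref{eq:cd} this reads $[\Delta]-[\Gamma]=[\Gamma]-[\Delta]$. So $\rho$ and $\tau\rho$ have homologous graphs, and $\tau$ acts trivially on $H^*(M')$.
\end{proof}

\section{A family with non-zero Hodge class}\label{sec:family}

\subsection{K3 surfaces of degree ten.}
Let $U$ be the moduli stack of polarised K3 surfaces $(S,D)$ with $D^2=10$ that have no divisor class $C$ with $C^2=0$ and $CD=4$. It is smooth and irreducible. In the Mukai lattice of $S$ put
$$e_1=(1,0,-1),\qquad e_2=(2,-D,2),\qquad\pt=(0,0,1).$$
Let $P=\IZ e_1\oplus\IZ e_2$ and $\Lambda=P^\perp$. The Hodge isometry
$$g(x)=-x+\langle x,e_1\rangle e_1+\langle x,e_2\rangle e_2$$
is $+1$ on $P$ and $-1$ on $\Lambda$, and $g(\pt)=-(5,-2D,4)$. For $\beta=-\frac25D$ and $\omega=\frac15D$ one has
$$e_1-ie_2=(1-2i)\exp(\beta+i\omega).$$

We recall some facts on Bridgeland's stability conditions $\sigma_{\beta,\omega}$, with central charge $\langle\exp(\beta+i\omega),-\rangle$ \cite[\S\S6, 10, 11]{Bridgeland}. For ample $\omega$, such a condition exists precisely when no algebraic $(-2)$-class of positive rank has central charge in $\IR_{\leq0}$. A stability condition with a central charge of this form equals $\sigma_{\beta,\omega}$, and $\omega$ is ample, as soon as all $\ko_x$ are stable of phase $1$. The other stable objects of phase $1$ are the shifts $E[1]$ of $\mu$-stable vector bundles of slope $\beta\omega$ \cite{Huybrechts}.

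\begin{lemma}\label{lem:lattice}---
1. For $(S,D)\in U$ the stability condition $\sigma_S:=\sigma_{\beta,\omega}$ exists, and $\Lambda$ has no algebraic class of square $-2$.

2. Smooth quadric sections of $V$ belong to $U$ and are not of quartic type.
\end{lemma}

\begin{proof}
1. A $(-2)$-class $(r,C,s)$ has real central charge if and only if $CD=-4r$, and the central charge is then $r-s$. The case $r=0$ is excluded since $D$ is ample. If $0<r\leq s$, the Hodge index theorem gives $2r^2-2\leq C^2\leq\frac85r^2$. So $r=1$ and $C^2=0$, or $r=2$ and $C^2=6$. Then $-C$, respectively $2(C+D)$, is isotropic of degree $4$.

2. An algebraic class of square $-1$ in $\Lambda^*$ is the projection of an isotropic algebraic class $(r,C,s)$ whose projection to $P^*$ is $\frac12(e_1+e_2)$. This means $s=r-1$, $CD=1-4r$ and $C^2=2r(r-1)$. The Hodge index theorem gives $0\leq r\leq3$, and then one of $\pm C$, $\pm(C+D)$ is isotropic of degree $1$ or $3$.

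It remains to exclude isotropic classes of degree $1,\ldots,4$ on $S\subset V$. Such a class yields a smooth elliptic curve $C\subset S$ of degree $3$ or $4$. Let $\ku$ be the tautological bundle on $\Gr(2,5)$. If $h^1(\ku^\vee|_C)=0$, then $h^0(\ku^\vee|_C)\leq4$ and $C$ lies in a quadric $\Gr(2,4)$. Otherwise $\ku^\vee|_C$ has a trivial quotient, and $C$ lies in a linear space $\IP^3\subset\Gr(2,5)$. Intersecting with the linear span of $C$, we find a plane or a quadric surface in $V$. But every surface in $V$ has degree divisible by $5$.
\end{proof}

\begin{lemma}\label{lem:FM}---
Let $S_0$ be a K3 surface with a stability condition $\sigma_0=\sigma_{\beta_0,\omega_0}$ whose central charge is a multiple of $\langle f_1-if_2,-\rangle$, where $f_1,f_2$ are orthogonal algebraic classes of square $2$. Let $w$ be an isotropic algebraic class with $\langle f_1,w\rangle=-1$ and $\langle f_2,w\rangle=-2$. Then there are $(S,D)\in U$ and an equivalence $D^b(S)\to D^b(S_0)$ that takes $\pt,e_1,e_2$ to $w,f_1,f_2$, and takes $\sigma_S$ to $\sigma_0$ up to the action of $\IC$.
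\end{lemma}

\begin{proof}
The number $-1+2i$ is primitive in the lattice $\IZ[i]$, so all semistable objects of class $w$ are stable. Their moduli space $S$ is a K3 surface. It is fine, and the universal family gives an equivalence \cite[\S\S6, 7]{BM}. On $S$ the classes $f_1,f_2$ have ranks $1$ and $2$. After a twist by a line bundle $f_1=(1,0,-1)$, and then $f_2=(2,-D,2)$ with $D^2=10$. All $\ko_x$ are stable of the same phase. Hence $\sigma_0$ becomes $\sigma_{\beta,\omega}$ after rotation and scaling, and $D$ is ample. An isotropic class $C$ of degree $4$ would give a $(-2)$-class $(1,-C,1)$ of central charge $0$. So $(S,D)\in U$.
\end{proof}

Apply the lemma to a surface $S\in U$, with $f_i=e_i$ and $w=g(\pt)$. By the Torelli theorem there is a unique isomorphism of the resulting polarised surface with $S$ for which the equivalence acts as $g$. We obtain an autoequivalence $\iota_S$ of $D^b(S)$ that acts as $g$ and fixes $\sigma_S$. An autoequivalence that fixes $\sigma_S$ and acts trivially on cohomology takes points to points, and is therefore the identity. Hence $\iota_S$ is characterised by these two properties, and $\iota_S^2\cong\mathrm{id}$.

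\begin{lemma}\label{lem:members}---
1. If $S$ is a smooth quadric section of $V$ with $\Pic(S)=\IZ D$, then $\iota_S$ generates a $\IZ/2$-action whose invariant category is the Kuznetsov component of the GM threefold branched along $S$.

2. There is a surface $S\in U$ of quartic type for which the same holds with a quartic double solid.
\end{lemma}

\begin{proof}
Write $T$ for spherical twists and $L$ for the tensor product with $\ko(1)$. By \cite{KP1} and \cite[Thm.\ 4.15]{BP}, $\Ku(X)$ is the invariant category for an action on the derived category of the branch surface. This action is generated by $T_\ku T_\ko L[-1]$ in the first case and by $(T_\ko L)^2[-1]$ in the second. As $H^2(\IZ/2,\IC^*)=0$, an action is determined by its generator.

1. The generator is conjugate to $\iota=T_\ko T_{\ku^\vee}L[-1]$. Using $v(\ku^\vee)=(2,D,3)$, one checks on $e_1,e_2,\pt$ and $D^\perp$ that $\iota$ acts as $g$, for any Picard rank.

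Let $K_x$ be the kernel of the evaluation map $\ku^\vee\otimes\ku_x\to\ko_x$. It has nine independent sections and no higher cohomology. It is globally generated, because $S\to\Gr(2,5)$ is an embedding. So $\iota(\ko_x)=E_x[1]$, where $E_x=\ker(\ko^9\to K_x)$ is a simple vector bundle with Mukai vector $(5,-2D,4)$. On a K3 surface of Picard rank one, a simple bundle with primitive isotropic Mukai vector is stable \cite[Prop.\ 3.14]{Mukai}. As $5$ and $2$ are coprime, $E_x$ is $\mu$-stable, and its slope is $\beta\omega$. Hence $\iota$ fixes $\sigma_S$, and $\iota=\iota_S$.

2. Let $(S_0,H)$ be any smooth quartic. The generator $\iota$ fixes $f_1=(1,0,-1)$ and $f_2=(1,-H,1)$, and acts as $-1$ on their complement. We have $f_1-if_2=(1-i)\exp(-\frac12H+\frac i2H)$. Curves of degree $\leq2$ on $S_0$ are rational and do not move, so there is no isotropic class of degree $2$. The computation of Lemma \ref{lem:lattice}, now with $CH=-2r$ and $2r^2-2\leq C^2\leq r^2$, shows that $\sigma_0=\sigma_{-H/2,H/2}$ exists and that no algebraic root is orthogonal to $f_1$ and $f_2$. This is the Gepner point of Toda \cite{Toda}.

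We have $\iota(\ko_x)=G_x[1]$, where $G_x=\ker(\ko^3\to I_x(1))$ is a bundle of rank $2$. A subsheaf $\ko(-C)\subset G_x$ gives a relation between three independent linear forms with coefficients in $H^0(\ko(C))$. So $h^0(\ko(C))\geq2$, and $CH\geq3$. Thus $G_x$ is $\mu$-stable, and $\iota$ fixes $\sigma_0$.

Now let $S_0$ contain a line $\ell$, and apply Lemma \ref{lem:FM} with $w=(-1,H-\ell,0)$. The equivalence carries $\iota$ to $\iota_S$. The projection of the point class of $S_0$ to $\Lambda^*$ has square $-1$.
\end{proof}

In both cases the stability condition induced on $\Ku(X)$ is $\tau$-invariant. So it is the Serre-invariant one.

\begin{proposition}\label{prop:family}---
There is an alteration $B\to U$, with family $q:\ks\to B$, such that the $\iota_S$ come from a $\IZ/2$-action on $D^b(\ks)$ over $B$. The invariant category is a good family.
\end{proposition}

\begin{proof}
1. Start with an alteration on which $D$ is a line bundle. For $t\gg0$ the $\sigma_{\beta,t\omega}$ form a stability condition over $B$ \cite[Thm.\ 25.1]{BLMNPS}. They exist on all fibres for all $t\geq1$. The projections of algebraic $(-2)$-classes to the span of $1,D,\pt$ lie in a fixed lattice and have square $\geq-2$. Their central charges do not vanish, and are therefore bounded away from $0$ for $t$ in a compact interval. So the support property holds uniformly, and we can deform to $t=1$ \cite[Thm.\ 22.2]{BLMNPS}. The relative moduli stacks for $\sigma_S$ are thus of finite type, with proper good moduli spaces \cite[Thm.\ 21.24]{BLMNPS}.

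2. The construction of $\iota_S$ can now be carried out with the relative moduli space of class $g(\pt)$. After a further alteration it gives a $B$-linear autoequivalence $\iota$. Its square is the tensor product with a line bundle from $B$. Extracting a square root on another alteration, we may assume that $\iota^2\cong\mathrm{id}$. The only obstruction to a $\IZ/2$-action lies in $H^3(\IZ/2,\ko(B)^*)=\{\pm1\}$ \cite[Cor.\ 3.4]{BP}. It can be computed on one fibre, so it vanishes by Lemma \ref{lem:members}. The invariant category $\kc$ is smooth and proper over $B$ \cite[\S3]{BP}.

3. Since $g=-1$ on $H^{2,0}$, the Serre functor of each fibre is $\tau[2]$ \cite{BO}. The relative Hochschild homology $HH_0(\kc/B)$ is a vector bundle compatible with base change \cite[\S3]{Perry}. The involution $\tau$ acts trivially on it at the GM fibres, hence everywhere. The Euler form factors through $HH_0$ \cite{Shklyarov}, so
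$$\chi(E,F)=\chi(E,\tau F)=\tfrac12\chi(\pi^*E,\pi^*F).$$
Together with Lemma \ref{lem:lattice} this proves $(*)$.

4. The stack of semistable objects in $\kc$ is the fixed stack of $\IZ/2$ on the corresponding stack $\mathfrak N$ for $\ks$. It is affine over $\mathfrak N$, so it has a good moduli space \cite{Alper}. We claim that this space is finite over that of $\mathfrak N$.

By \cite{AHR}, \'etale locally on the good moduli space one has $[\mathfrak N/(\IZ/2)]=[A/G]$ and $\mathfrak N=[A/G']$. Here $A$ is affine, $G$ is reductive, and $G'$ is the kernel of a homomorphism $G\to\IZ/2$. The fixed stack is the union of the stacks $[A^h/Z_{G'}(h)]$, where $h$ runs through the finitely many $G'$-conjugacy classes of involutions in $G\setminus G'$. By Luna's theorem \cite{Luna}, each map $A^h/\!\!/Z_{G'}(h)\to A/\!\!/G'$ is finite.
\end{proof}

\begin{proposition}\label{prop:lambda}---
The Hodge class $\lambda=c_1(q_*\omega_{\ks/B})\in H^2(B,\IQ)$ is not zero.
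\end{proposition}

\begin{proof}
It suffices to prove this on $U$. The lattice $\Lambda$ is the orthogonal complement of $D_6(-1)$ in the even unimodular lattice of signature $(2,26)$. Let $\Psi$ be the quasi-pull-back of the Borcherds form $\Phi_{12}$ to the period domain of $\Lambda$ (\cite{BKPS}, \cite[\S3]{LO}). It is a modular form of weight $12+30=42$ and character $\det$ for the stable orthogonal group. Its zeros are the hyperplanes orthogonal to those projections of roots that have negative square. The minimal norms in the four classes of $D_6^*/D_6$ are $0,1,\frac32,\frac32$. So these are exactly the hyperplanes orthogonal to the roots of $\Lambda$ and to the vectors of square $-1$ in $\Lambda^*$.

The monodromy over $U$ fixes $P$, so $\Psi^2$ is a section of the $84$th power of the Hodge bundle on $U$. By Lemma \ref{lem:lattice} it vanishes precisely at the surfaces of quartic type. These exist by Lemma \ref{lem:members}, and the smooth quadric sections of $V$ are not among them. Hence $84\lambda$ is the class of a non-zero effective divisor $T\subset U$.

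Let $Q\subset|\ko_V(2)|$ be the set of smooth members. It is the complement of an irreducible subvariety of a projective space, so $H^1(Q)=0$. The map $Q\to U\setminus T$ is dominant \cite{Mukai2}, hence $H^1(U\setminus T)=0$. By the Gysin sequence, the components of $T$ are linearly independent in $H^2(U)$. Therefore $\lambda\neq0$.
\end{proof}

\section{Connectedness}\label{sec:conn}

\begin{lemma}\label{lem:spread}---
Assume $(**)$ for the fibres of a good family. Let $\km'\subset\km_v$ be a connected component such that $f:\km'\to B$ has connected fibres. If the fibres over a Zariski dense subset of $B$ are null, then all fibres are null.
\end{lemma}

\begin{proof}
Clearly $\tau$ preserves $\km'$. If $m\geq2$, the strictly semistable locus of $\km_v$ is connected and meets all fibres, by \ref{ss:ind}. So it is disjoint from $\km'$.

Let $R=\bigoplus_iR^if_*\IQ$, and let $R^-$ be its anti-invariant part. As $f$ is flat and proper, integration along the fibres defines a morphism of constructible sheaves $R^-\otimes R\to\IQ_B$. The set where it is non-zero is constructible. It is also open in the classical topology, because the target is constant. Since it misses a Zariski dense set, it is empty.
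\end{proof}

\begin{theorem}\label{thm:conn}---
For every quartic double solid or GM threefold and every $v\neq0$, the space $M_v$ is connected.
\end{theorem}

\begin{proof}
1. {\sl Reduction to the family of section \ref{sec:family}.} By Corollary \ref{cor:flat} and Lemma \ref{lem:members}, connectedness for all classes of a given multiplicity holds either for all the threefolds and all fibres of that family, or for none of them. We assume $(**)$, and suppose that connectedness fails in multiplicity $m$.

In any good family, a finite \'etale base change makes the components of $\km_v$ have connected fibres. Apply Lemma \ref{lem:spread} to versal families of GM threefolds. It shows that the conclusion of Proposition \ref{prop:null} holds for every GM threefold, including the special ones.

Now take the family over $B$ of Proposition \ref{prop:family}, after such a base change, and a class $v$ of multiplicity $m$ with disconnected moduli spaces. The very general fibre comes from a special GM threefold. A second application of the lemma shows that $d$ is odd, that $\tau$ preserves all components of $\km_v$, and that some component $\km'$ has only null fibres.

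Let $\km''$ be another component of $\km_v$ if $m=1$, and let $\km''=\km_{v_0}$ if $m\geq2$. For $F\in\km''$, neither $F^{\oplus m}$ nor $\tau F^{\oplus m}$ lies in $\km'$. For an untwisted family $\kf$ over $N\to B$ as in section \ref{sec:chern}, put
$$\kappa(\kf):=p_*c_{d+1}(\xi_\kf)\in H^2(N).$$
We shall show that $\kappa(\kf)=0$ for all $\kf$.

2. {\sl The anti-invariant part does not contribute.} Decompose $x=\ch(\xi_\kf)$ as $x^++x^-$ under the action of $\tau$ on the second factor of $Z=N\times_B\km'$. We have $\tau^*x=\ch(\xi_{\tau\kf})$. The objects $F_n$ and $\tau F_n$ lie in the same connected component of the moduli stack of their fibre. So $x^-$ vanishes on every fibre of $p$. In other words, it lies in the first step of the Leray filtration, with leading term in $H^1(N,R^-)$.

Expand $c_{d+1}$ as a polynomial in the components of $x^+$ and $x^-$. The terms linear in $x^-$ are anti-invariant, so $p_*$ kills them. A term of higher order in $x^-$ is a product $zz'$ of two classes in the first step of the filtration, with $z$ anti-invariant. The Leray spectral sequence is multiplicative, so $p_*(zz')$ is the image of the leading terms under
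$$H^1(N,R^-)\otimes H^1(N,R)\to H^2(N,R^-\otimes R)\to H^2(N,\IQ).$$
The last map is zero, because the fibres of $\km'$ are null. Hence $\kappa(\kf)$ can be computed from $x^+$ alone.

3. {\sl The invariant part.} By adjunction,
$$x^+=-\tfrac12\ch\RHom_{\ks}(\pi^*\kf,\pi^*\ke),$$
and this is given by Riemann--Roch on the K3 surfaces. Choose $\iota$-invariant classes $G_1,G_2\in K_0(\ks)_\IQ$ whose restrictions to the fibres have Mukai vectors $e_1,e_2$. The action of $\iota$ on $H^*(N\times_B\ks)$ preserves the Leray filtration and induces $g$ on the coefficients of the spectral sequence. The invariant part is therefore a free $H^*(N)$-module with basis $\ch(G_1),\ch(G_2)$. Thus
$$\ch(\pi^*\kf)=y_1\ch(G_1)+y_2\ch(G_2),\qquad y_i\in H^{\rm even}(N).$$
The part of $y_1e_1+y_2e_2$ of degree zero is $v$. Let $u(\kf)\in H^2(N)\otimes P$ be the part of degree two.

Now $x^+$ is a linear combination of $y_1^\vee$ and $y_2^\vee$, with coefficients in $H^*(\km')$ that do not depend on $\kf$. By base change and the projection formula,
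\begin{equation}\label{eq:kappa}
\kappa(\kf)=\kappa_0|_N+k(u(\kf))
\end{equation}
for a class $\kappa_0\in H^2(B)$ and a linear form $k:P\to\IQ$, both independent of $\kf$.

4. {\sl Families outside $\km'$.} If $\kf=\kf_0^{\oplus m}$ for a family $\kf_0$ in $\km''$, then $\kappa(\kf)=0$ by \eqref{eq:cd1}. Take first a non-constant family over a projective curve mapping to one fibre of $\km''\to B$. Then $k(\deg u(\kf))=0$. Twisting $\kf$ by a line bundle on the curve shows that also $k(v)=0$. By \ref{ss:univ}, applied to $\pi^*\kf$, the vectors $v$ and $\deg u(\kf)$ span $P_\IQ$. So $k=0$.

Next take for $N$ an alteration of an irreducible component of $\km''$. It is an alteration of $B$ as well, so \eqref{eq:kappa} gives $\kappa_0=0$. Hence $\kappa(\kf)=0$ for all $\kf$.

5. {\sl Families inside $\km'$.} Let $\km^\circ\subset\km'$ be the smooth open subset of non-fixed objects, and let $\kf$ be a family in $\km^\circ$. Along $\Delta$ and $\Gamma$ the universal family is $\kf\otimes L$ and $\tau\kf\otimes L_1$, respectively. We have $c_1(L)=c_1(L_1)$, since our normalisation is $\tau$-invariant. Relative Serre duality on $\ks$ gives
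$$\Ext^2(\kf,\tau\kf)=\Ext^2_\ks(\pi^*\kf,\pi^*\kf)=(q_*\omega_{\ks/B})^{-1}|_N .$$
So $c_1(L')=c_1(L)-\lambda$. As $d$ is odd, \eqref{eq:cd1} becomes
$$\kappa(\kf)=-\lambda|_N .$$
Taking alterations of the components of $\km^\circ$, we conclude from step 4 that $\lambda$ vanishes on $\km^\circ$.

6. {\sl The contradiction.} The fixed objects have codimension $\geq1$ in every fibre of $\km'$. The very general fibre is not of quartic type, so there they have codimension $\geq2$, by \ref{ss:fixed} and Lemma \ref{lem:delta}. Hence $\km'\setminus\km^\circ$ has codimension $\geq2$ in $\km'$.

Let $N$ be a quasi-projective resolution of an irreducible component of $\km'$. By step 5, $\lambda|_N$ is the class of a rational combination of exceptional divisors. This combination is numerically trivial over $\km'$, so it is zero by the negativity lemma. But $N\to B$ is an alteration. Therefore $\lambda=0$ on $B$, contrary to Proposition \ref{prop:lambda}.
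\end{proof}

\section{Factoriality and Kodaira dimension}\label{sec:fact}

\begin{proof}[Proof of Theorem A]
A connected normal space is irreducible. So everything except factoriality follows from Proposition \ref{prop:local} and Theorem \ref{thm:conn}.

Let $|v|^2\geq10$. A local complete intersection that is regular in codimension $\leq3$ is locally factorial, by Grothendieck \cite[Exp.\ XI, Cor.\ 3.14]{SGA2}. This applies to $\gM_v$. We descend to $M_v$ by Drezet's method \cite{Drezet}, as in \cite[Thm.\ 5.3]{KLS}.

If $m\geq2$, the strictly semistable locus of $M_v$ has codimension at least $2|v_0|^2(m-1)-1\geq2$. So a prime divisor $Y\subset M_v$ meets the stable locus. The closure in $\gM_v$ of the preimage of this intersection is the zero locus of a section of a line bundle $L$. Scalar automorphisms act trivially on $L$.

Let $E=\bigoplus E_i^{\oplus n_i}$ be polystable, with $v(E_i)=m_iv_0$. The group $\prod\mathrm{GL}(n_i)$ acts on the fibre of $L$ at $E$ by a character. This character does not change as $(E_i)_i$ moves in the stack $\prod\gM_{m_iv_0}$, which is connected by Theorem \ref{thm:conn}. At the point $(F^{\oplus m_i})_i$, with $F\in M_{v_0}$, it is the restriction of a character of $\mathrm{PGL}(m)$, hence trivial. So $L$ and its section descend to $M_v$ \cite[Thm.\ 10.3]{Alper}, and $Y$ is a Cartier divisor.
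\end{proof}

\begin{proof}[Proof of Theorem B]
All objects in $M_v$ are stable, and there is a universal family because $\chi$ is unimodular. The singular points are the fixed objects $E=\pi_*F$. There $M_v$ is a hypersurface in
$$\Ext^1(E,E)=\Ext^1(F,F)\oplus\Ext^1(F,\iota F),$$
and the quadratic part of its equation is the Yoneda square. By Serre duality the Yoneda pairing is non-degenerate and satisfies $x\circ y=-y\circ\tau(x)$. So it is symmetric and non-degenerate on the second summand, where $\tau=-1$. This summand has dimension $c+1\geq4$ by \eqref{eq:c}. The singularity is therefore the total space of a deformation of an $A_1$ surface singularity, and is rational \cite{Elkik}. Being Gorenstein, it is canonical. In particular the Abel--Jacobi map descends from a resolution to $M_v$.

The line bundles $K_{M_v}$ and $\det\RHom(\ke,\ke)$ agree on the smooth locus, hence everywhere. So \eqref{eq:K} gives $K_{M_v}\equiv2a^*\Theta$.

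Let $Y$ be either $M_v$ or a component of a general fibre of $M_v\to a(M_v)$. Then $Y$ has canonical singularities and $K_Y\equiv2a^*\Theta$. Easy addition gives $\kappa(Y)\leq\dim a(Y)$. On a projective manifold one has $\kappa(K+L)\leq\kappa(K)$ for numerically trivial $L$ \cite[Thm.\ 3.1]{CP}. Applied to a resolution of $Y$, this gives the opposite inequality. So the fibres have Kodaira dimension $0$, and $\kappa(M_v)=\dim a(M_v)$.

A primitive $v$ with $|v|^2>25$ has a coordinate of absolute value $\geq5$. By Proposition \ref{prop:image}, $a$ is then surjective for very general $X$. The relative moduli space is proper and Abel--Jacobi classes vary continuously, so $a$ is surjective for all $X$.
\end{proof}

\begin{remark}---
The exceptions in Theorem A are necessary. For $|v|^2=2$ on a double solid this is shown in \cite{APR}. Let $v=2w$ with $|w|^2=1$. The stable objects of $\kd$ with Mukai vector $w$ form a fourfold, in which the $\iota$-invariant ones form a surface. The remaining ones give a divisor of fixed objects in $M_v$, along which $M_v$ is singular. So $M_v$ is never normal for $|v|^2=4$. We have not determined the number of its irreducible components in this case.
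\end{remark}

\end{document}
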